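\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=15cm,textheight=21cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hr}{H^1_{\rm rad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The exact number of positive normalized solutions]{The exact number of positive normalized solutions for the NLS equation with combined nonlinearities}
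\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the positive solutions of
\[
-\Delta u=\lambda u+\mu|u|^{q-2}u+|u|^{p-2}u\quad\text{in $\R^N$},\qquad \int_{\R^N}|u|^2=a^2,
\]
for every $N\ge1$, every $a,\mu>0$, and all exponents $2<q<2+4/N<p\le 2^*$. There is a threshold $a^*$ such that, up to translations, there are exactly two positive solutions if $a<a^*$, exactly one if $a=a^*$, and none if $a>a^*$. The energy has a local minimizer on the mass constraint if and only if $a<a^*$, and it is unique up to symmetries. For $p<2^*$ and $a<a^*$, one of the two standing waves is orbitally stable and the other is unstable.
\end{abstract}

\maketitle

\section{Introduction}

The Schr\"odinger equation with two power nonlinearities
\begin{equation}\label{nls}
i\Psi_t+\Delta\Psi+|\Psi|^{p-2}\Psi+\mu|\Psi|^{q-2}\Psi=0\qquad\text{in $\R^N$},
\end{equation}
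studied systematically by T. Tao, M. Visan and X. Zhang \cite{TVZ}, preserves the $L^2$-norm and the energy
\[
E_\mu(u)=\int_{\R^N}\Big(\frac12|\nabla u|^2-\frac1p|u|^p-\frac\mu q|u|^q\Big).
\]
Its standing waves $e^{-i\lambda t}u(x)$ of prescribed mass solve
\begin{equation}\label{stat}
-\Delta u=\lambda u+\mu|u|^{q-2}u+|u|^{p-2}u,\qquad u\in S_a:=\{u\in H^1(\R^N,\C):|u|_2=a\},
\end{equation}
where $\lambda\in\R$ is unknown. They are the critical points of $E_\mu|_{S_a}$. We consider two focusing terms lying on opposite sides of the $L^2$-critical exponent:
\begin{equation}\label{hyp}
N\ge1,\qquad \mu>0,\qquad 2<q<\bar p:=2+\frac4N<p<+\infty,\qquad p\le2^*.
\end{equation}
Here $2^*=2N/(N-2)$ for $N\ge3$, and $2^*=+\infty$ otherwise. We write $\gamma_s:=N(s-2)/(2s)$.

For $p<2^*$, N. Soave \cite[Theorem 1.3]{So1} found two positive solutions of \eqref{stat}, a local minimizer and a mountain pass point, under a condition which can be written as
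\begin{equation}\label{soave}
\mu^{p\gamma_p-2}a^{2(p-q)}<K_0,
\end{equation}
with $K_0$ given in terms of Gagliardo--Nirenberg constants. He also proved that, under \eqref{soave}, the set $Z_{a,\mu}$ of ground states (solutions of least energy on $S_a$) is not empty and consists of local minimizers. For $p=2^*$ the two solutions were obtained, under similar smallness conditions, in \cite{So2,JJLV,JL,WW1}. T. Liu and Y. Wu \cite{LW} enlarged the range up to the value at which the Pohozaev manifold degenerates, and another variational construction is given in \cite{BM}. In the opposite direction, there is no positive solution when the left hand side of \eqref{soave} is large, by the results of J. Wei and Y. Wu \cite{WW2} for $p=2^*$, and of L. Jeanjean, J. Zhang and X. Zhong \cite{JZZ} for $p<2^*$. The latter paper also provides a global continuum of positive solutions, and uniqueness when $|\lambda|$ is small or large.

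These results do not say how many positive solutions there are for a general mass. For $N=1$ the question reduces to the study of an explicit integral, see \cite{Ma,KLT}. For $N\ge2$ there are two difficulties. First, the positive solution with a given $\lambda$ need not be unique: J. D\'avila, M. del Pino and I. Guerra \cite{DPG} found three for $N=3$, $q<4$ and $p$ close to $6$. Second, even where uniqueness holds, one has to control the oscillations of the mass as a function of $\lambda$. Recently L. Song and W. Zou \cite{SZ} proved, for $p<2^*$, uniqueness at fixed $\lambda$ when $N\ge5$, and for restricted exponents when $N=2,3,4$. They also proved uniqueness at fixed mass when $p\le\bar p$, where the mass is monotone. For powers of opposite signs in $\R^3$, H. Luo \cite{Luo} proved monotonicity of the mass in several ranges, and uniqueness of its critical point when the focusing exponent is close to $\bar p$. Under \eqref{hyp} the mass is not monotone, and to our knowledge the count for all masses was open in every dimension $N\ge2$.

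\subsection{Main results}

We obtain the count in the whole range \eqref{hyp}.

\begin{theorem}\label{thm:count}
Assume \eqref{hyp}. There exists $K^*=K^*(N,p,q)\in(0,+\infty)$ such that, for every $a>0$ and up to translations, problem \eqref{stat} has:
\begin{itemize}
\item[$i$)] exactly two positive solutions, if $\mu^{p\gamma_p-2}a^{2(p-q)}<K^*$;
\item[$ii$)] exactly one positive solution, if $\mu^{p\gamma_p-2}a^{2(p-q)}=K^*$;
\item[$iii$)] no positive solution, if $\mu^{p\gamma_p-2}a^{2(p-q)}>K^*$.
\end{itemize}
\end{theorem}

For fixed $\mu$, let $a^*$ be the value of $a$ in case ($ii$), and let $(\lambda^*,u^*)$ be the corresponding radial solution. To describe the solutions we use the following terminology.

\begin{definition}
Let $(\lambda,u)$ be a positive radial solution of \eqref{stat}, and let
\[
L:=-\Delta-\lambda-\mu(q-1)u^{q-2}-(p-1)u^{p-2},\qquad T:=\Big\{\varphi\in\Hr:\int_{\R^N}u\varphi=0\Big\}.
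\]
The \emph{index} of $u$ is the largest dimension of a subspace of $T$ on which the quadratic form of $L$ is negative definite. We call $u$ \emph{degenerate} if $L\varphi\in\R u$ for some $\varphi\in T\setminus\{0\}$.
\end{definition}

\begin{theorem}\label{thm:curve}
Assume \eqref{hyp}. The positive radial solutions, of all masses, form a single $C^1$ curve in $\R\times\Hr$. It consists of two arcs $(\tilde\lambda_a,\tilde u_a)$ and $(\hat\lambda_a,\hat u_a)$, $0<a<a^*$, with $\tilde u_a,\hat u_a\in S_a$, joined at $(\lambda^*,u^*)$. Moreover:
\begin{itemize}
\item[$i$)] $u^*$ is the only degenerate solution, $\tilde u_a$ has index $0$, and $\hat u_a$ has index $1$;
\item[$ii$)] $\hat\lambda_a<\tilde\lambda_a<0$, the quotient $\hat u_a/\tilde u_a$ is radially decreasing, and $E_\mu(\tilde u_a)<\min\{0,E_\mu(\hat u_a)\}$.
\end{itemize}
\end{theorem}

Let $\cO(u):=\{e^{i\theta}u(\cdot-y):\theta\in\R,\ y\in\R^N\}$. We say that $u$ is \emph{orbitally stable} if for every $\eps>0$ there is $\delta>0$ such that the solutions of \eqref{nls} starting within $H^1$-distance $\delta$ from $\cO(u)$ are global and stay within distance $\eps$ from $\cO(u)$.

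\begin{theorem}\label{thm:stab}
Assume \eqref{hyp}.
\begin{itemize}
\item[$i$)] The set of local minimizers of $E_\mu|_{S_a}$ is $\cO(\tilde u_a)$ if $a<a^*$, and is empty if $a\ge a^*$.
\item[$ii$)] If $p<2^*$, then for every $a<a^*$ the solution $\tilde u_a$ is orbitally stable, and $\hat u_a$ is not.
\end{itemize}
\end{theorem}

For comparison, \cite[Theorem 1.4]{So1} gives the stability of the set $Z_{a,\mu}$ for small $\mu$. Instability in the stronger sense of blow-up is known under additional conditions, see \cite{So1,FO}. Combining Theorem \ref{thm:stab} with \cite[Theorem 1.3]{So1}, we obtain at once the uniqueness of the ground state.

\begin{corollary}
Assume \eqref{hyp}, $p<2^*$ and \eqref{soave}. Then $Z_{a,\mu}=\cO(\tilde u_a)$.
\end{corollary}

\begin{remark}
The constant $K^*$ is not explicit. For every $a<a^*$ the function $\tilde u_a$ has the least energy among positive solutions, but outside \eqref{soave} we do not compare its energy with that of sign-changing or complex-valued solutions. We also do not study the dynamics when $a=a^*$ or $p=2^*$.
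\end{remark}

The strategy is to show that the set of solutions turns in the same direction at each degenerate point. This scheme is classical for Dirichlet problems in a ball \cite{KLO,OS}. Here the parameter is the mass, and we write the elements of $T$ as infinitesimal radial displacements of the density $u^2$. This substitution, and the resulting formula for the second variation, appear in \cite{Luo} for $N=3$ and powers of opposite signs. We also use a pointwise Pohozaev inequality found in \cite{SZ}. The main new ingredients are the bound on the index of an arbitrary positive solution (Proposition \ref{prop:index}), and the sign of the third variation at a degenerate one (Proposition \ref{prop:cubic}). Neither requires uniqueness at fixed $\lambda$.

Section \ref{sec:pre} contains a priori estimates, and Section \ref{sec:var} the two variation formulas. The two propositions just mentioned are proved in Sections \ref{sec:index} and \ref{sec:deg}. Theorems \ref{thm:count} and \ref{thm:curve} are proved in Section \ref{sec:global}, and Theorem \ref{thm:stab} in Section \ref{sec:stab}.

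\medskip

From now on \eqref{hyp} holds and $\mu$ is fixed. We denote by $|\cdot|_s$ and $\|\cdot\|$ the norms of $L^s$ and $H^1$, and by $\Hr$ the space of real radial $H^1$ functions (even functions, if $N=1$). For functions of $r=|x|$ we write $D:=r\,d/dr$. \emph{Integrals in $r$ written without a differential are taken with respect to $dr/r$}, over $(0,+\infty)$ unless otherwise indicated. For radial functions, $\la v,w\ra:=\int r^Nvw$ is the $L^2$ product divided by $|\mathbb S^{N-1}|$. All sums run over $s\in\{q,p\}$, and $\kappa_s:=s\gamma_s=N(s-2)/2$, so that
\[
0<\kappa_q<2<\kappa_p,\qquad 0<\gamma_q<\gamma_p\le1.
\]

\section{Preliminaries}\label{sec:pre}

\subsection*{Basic identities}
Let $\omega:=-\lambda$. Every solution of \eqref{stat} is bounded (by \cite{BK}, if $p=2^*$), vanishes at infinity, and satisfies the Pohozaev identity \cite{BL}. Hence
\begin{equation}\label{poh}
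|\nabla u|_2^2=\mu\gamma_q|u|_q^q+\gamma_p|u|_p^p,\qquad \omega|u|_2^2=\mu(1-\gamma_q)|u|_q^q+(1-\gamma_p)|u|_p^p,
\end{equation}
and in particular $\omega>0$. A positive solution is smooth and, after a translation, radial with $u'<0$ for $r>0$ (see \cite{GNN}; for $N=1$ this is elementary). By the maximum principle, the set of positive radial solutions is
\[
\Sigma:=\big\{(\omega,u)\in(0,+\infty)\times(\Hr\setminus\{0\}):-\Delta u+\omega u=f(u)\big\},\qquad f(t):=\mu t_+^{q-1}+t_+^{p-1}.
\]
To $(\omega,u)\in\Sigma$ we associate the functions
\begin{gather*}
h_q:=\mu u^{q-2},\qquad h_p:=u^{p-2},\qquad V_s:=(s-2)h_s,\qquad h:=\sum h_s,\qquad V:=\sum V_s,\\
G:=\sum(\kappa_s-2)V_s,\qquad X:=-\frac{Du}{u},\qquad \rho:=r^Nu^2,\qquad \sigma:=r^{N-2}u^2.
\end{gather*}
Thus $L=-\Delta+\omega-h-V$. Since $V_p/V_q$ decreases strictly to $0$, there is $r_1\in[0,+\infty)$ such that
\begin{equation}\label{signG}
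G>0\ \text{ on }(0,r_1),\qquad G<0\ \text{ on }(r_1,+\infty).
\end{equation}
The definitions give
\begin{equation}\label{id1}
D\rho=(N-2X)\rho,\quad D\sigma=(N-2-2X)\sigma,\quad Dh_s=-XV_s,\quad D(\rho h_s)=(N-sX)\rho h_s.
\end{equation}
The equation for $u$ reads
\begin{equation}\label{ric}
DX=X^2-(N-2)X+r^2(h-\omega),
\end{equation}
and it implies
\begin{equation}\label{id2}
D(\sigma X)=\rho(h-\omega)-\sigma X^2,\qquad D(\sigma DX)=\rho(2h-2\omega-XV).
\end{equation}
By comparison,
\begin{equation}\label{decay}
u(t)\le u(r)e^{-(t-r)\sqrt{\omega/2}}\qquad\text{if $t\ge r$ and $h(r)\le\omega/2$}.
\end{equation}
In particular $X\to+\infty$ as $r\to+\infty$. On the other hand, $u'/u$ is bounded by the Harnack inequality and gradient estimates.

\subsection*{A priori estimates}
For $N\ge2$ and $p<2^*$, the first inequality below is in \cite[Section 2]{SZ}.

\begin{lemma}\label{lem:poh}
Let $\beta:=1$ if $N\ge2$, and $\beta:=2$ if $N=1$. Then
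\[
DX\ge\beta r^2\sum\frac{V_s}{s},\qquad X\ge\frac\beta2r^2\sum\frac{V_s}s.
\]
\end{lemma}

\begin{proof}
The function $\Pi:=\sigma DX-\rho\sum V_s/s$ vanishes at $0$ and at infinity. By \eqref{id1} and \eqref{id2},
\begin{equation}\label{DPi}
D\Pi=2\rho\Big(\sum(1-\gamma_s)h_s-\omega\Big).
\end{equation}
The bracket is strictly decreasing, so $\Pi>0$. This is the first inequality for $N\ge2$. If $N=1$, then $y:=-u'/u$ satisfies $y^2=\omega-2\sum h_s/s$. Hence $y'=\sum V_s/s$ is decreasing, $y\ge ry'$, and $DX=ry+r^2y'\ge2r^2y'$. The second inequality follows by integration, as each $V_s$ is decreasing.
\end{proof}

\begin{lemma}\label{lem:comp}
There is $C=C(N,p,q,\mu)$ such that every $(\omega,u)\in\Sigma$ satisfies
\begin{equation}\label{univ}
u(r)\le C\min\big\{r^{-2/(q-2)},\,r^{-2/(p-2)}\big\}.
\end{equation}
For every $a>0$, the set $\{(\omega,u)\in\Sigma:|u|_2\ge a\}$ is compact in $\R\times\Hr$, and $|u|_\infty$ is bounded on it.
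\end{lemma}

\begin{proof}
By Lemma \ref{lem:poh}, $D(1/h)=XV/h^2\ge cr^2$. Thus $h\le Cr^{-2}$, which gives \eqref{univ} and, by \eqref{decay},
\begin{equation}\label{exp}
u(r)\le C\omega^{1/(q-2)}e^{-r\sqrt{\omega/2}}\qquad\text{for }r\ge C\omega^{-1/2}.
\end{equation}
Since $q<\bar p<p$, the right hand side of \eqref{univ} belongs to $L^2(\R^N)$.

Let $(\omega_n,u_n)\in\Sigma$ with $|u_n|_2\ge a$. By Helly's theorem and dominated convergence, a subsequence converges in $L^2$ to some $u\ne0$. Hence $u_n(\bar r)\ge c>0$ for some $\bar r>0$ and all large $n$. It follows from \eqref{exp} that $\omega_n$ is bounded, and from \eqref{poh} that it is bounded away from $0$.

We claim that $u_n(0)$ is bounded. If $p<2^*$, then \eqref{poh} bounds $\|u_n\|$, and the claim follows by elliptic regularity. Let $p=2^*$. By Lemma \ref{lem:poh} and \eqref{ric}, we have $DX\ge\frac{q-2}qr^2h\ge\frac{q-2}{q}(DX+X(N-2-X))$, that is,
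\begin{equation}\label{logistic}
DX\ge\frac{q-2}2X(N-2-X).
\end{equation}
For the solution $u_n$, let $r_n:=h(0)^{-1/2}\le u_n(0)^{-2/(N-2)}$. From $-\Delta u_n\le u_n(0)r_n^{-2}$ we get $u_n(r_n)\ge u_n(0)/2$, so that $X(r_n)\ge c$ by Lemma \ref{lem:poh}. As $X$ is increasing, \eqref{logistic} yields $X\ge\frac34(N-2)$ for $r\ge Cr_n$, with $C$ independent of $n$. If $u_n(0)\to+\infty$ along a subsequence, then
\[
u_n(\bar r)\le u_n(0)(Cr_n/\bar r)^{3(N-2)/4}\le C'u_n(0)^{-1/2}\to0,
\]
a contradiction.

Therefore $u_n\to u$ in $L^q\cap L^p$, and $u_n=(-\Delta+\omega_n)^{-1}f(u_n)$ converges in $H^1$ along a subsequence.
\end{proof}

By Lemma \ref{lem:comp}, \eqref{exp} and elliptic estimates, a convergent sequence in $\Sigma$ also converges in $C^2_{\rm loc}$, and satisfies a uniform bound $u_n\le Ce^{-cr}$.

\subsection*{Tempered functions}
We call a smooth radial function $\chi$ on $\R^N$ \emph{tempered} if $D^k\chi$ has at most polynomial growth for every $k\ge0$. By \eqref{ric}, $X$ is tempered. For a tempered $\chi$ we always write
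\begin{equation}\label{defchi}
\psi:=-D\chi,\qquad z:=\frac{D(\rho\chi)}{2\rho}=\Big(\frac N2-X\Big)\chi-\frac\psi2,\qquad \varphi_\chi:=uz\in T.
\end{equation}
The functions $D^k\psi$ and $D^kX$ are $O(r^2)$ at the origin, and $u$ decays exponentially. This is why no boundary terms appear in the integrations by parts below.

Conversely, if $z$ is tempered and $\int\rho z=0$, then $uz=\varphi_\chi$ with
\begin{equation}\label{inv}
\chi=\frac2\rho\int_0^r\rho z=-\frac2\rho\int_r^\infty\rho z.
\end{equation}
The first expression shows that $\chi$ is smooth. The second, with \eqref{decay} and \eqref{defchi}, shows that it is tempered. In particular the functions $\varphi_\chi$ include $T\cap C_c^\infty$, and so are dense in $T$.

\begin{lemma}\label{lem:temp}
Let $\varphi=uz\in T$ solve $L\varphi=-\tau u$, with $\tau\in\R$. Then $\varphi=\varphi_\chi$ for a tempered $\chi$, and $\int\rho(Vz-\tau)=0$.
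\end{lemma}

\begin{proof}
For large $r$ we have $\omega-h-V>0$ and $L(r^2u)=(4X-2N-r^2V)u\ge u$. By the maximum principle, $|z|\le Cr^2$ for large $r$. The equation reads $D(\sigma Dz)=\rho(\tau-Vz)$, and $\sigma Dz=r^{N-1}(u\varphi'-u'\varphi)$ vanishes at $0$ and at infinity. This gives the last assertion, and also $\sigma Dz=\int_r^\infty\rho(Vz-\tau)$. Thus $Dz$ has polynomial growth by \eqref{decay}, and the equation shows that $z$ is tempered.
\end{proof}

\section{Variations of the energy preserving the mass}\label{sec:var}

For $(\omega,u)\in\Sigma$ we define the symmetric operator
\[
\cM\psi:=-\frac\rho4D\Big(\frac{D(\rho\psi)}{r^2\rho}\Big)+\Big(\sigma DX-\frac{\rho V}4\Big)\psi,
\]
which equals $-\frac14D(\sigma D\psi)$ plus a term of order zero, and the cubic form
\begin{align*}
\cC(\chi):={}&\int\sigma\psi(D\psi-\psi)^2+2\int\sigma\psi^3DX\\
&+\sum\int\rho V_s\Big[\frac{(\kappa_s-1)(\kappa_s-2)}6X\chi^3+\frac{\kappa_s-2}4\chi\psi^2-\frac{s+2}{24}\psi^3\Big].
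\end{align*}

\begin{lemma}\label{lem:var}
Let $\chi$ be tempered and $\varphi=\varphi_\chi$. Then
\begin{equation}\label{second}
\la L\varphi,\varphi\ra=\int\psi\,\cM\psi-\frac12\int\rho XG\chi^2.
\end{equation}
If in addition $L\varphi=-\tau u$, then
\begin{equation}\label{third}
\frac13\la f''(u)\varphi^2,\varphi\ra-\tau\la\varphi,\varphi\ra=\cC(\chi).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\chi$ has compact support in $\R^N$. For small $\eps$ let
\[
g:=1+\eps\chi,\qquad R:=\frac rg,\qquad J:=D\log R=1+\frac{\eps\psi}g,\qquad \theta:=1-\frac1J,\qquad Y:=\frac{D(\rho\theta)}{2\rho},
\]
and define $u_\eps>0$ by $R^Nu_\eps(R)^2=\rho(r)/J(r)$. Then $|u_\eps|_2=|u|_2$ and $-Ru_\eps'(R)/u_\eps(R)=X+Y$. Therefore
\[
e(\eps):=\frac{2E_\mu(u_\eps)}{|\mathbb S^{N-1}|}=\int\sigma g^2(X+Y)^2-\sum\frac2s\int\rho h_sg^{\kappa_s}J^{1-s/2}.
\]
We expand $e(\eps)$ in two ways.

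\medskip
\noindent\textbf{Step 1) Expansion in terms of $\chi$.} Since $Dg=(1-J)g$, for $F$ vanishing at $0$ and at infinity we have
\begin{equation}\label{parts}
\int Fg^k(J-1)=\frac1k\int g^kDF.
\end{equation}
Using $\theta=J-1-J\theta^2$, and then \eqref{parts} and \eqref{id2}, we find
\begin{align*}
2\int\sigma g^2XY&=\int\sigma g^2\theta(2JX-DX)=\int\sigma g^2J\theta^2DX+\int g^2(J-1)(2\sigma X-\sigma DX)\\
&=\int\sigma g^2J\theta^2DX+\int g^2\Big(\frac12\rho XV-\sigma X^2\Big).
\end{align*}
In the potential terms we insert
\[
\frac2sJ^{1-s/2}=\frac2s-\frac{s-2}s(J-1)+\frac{s-2}4(J-1)^2-\frac{(s-2)(s+2)}{24}(J-1)^3+O(\eps^4),
\]
and apply \eqref{parts} with $F=\rho h_s$ to the linear term. The result is
\begin{equation}\label{expand}
e(\eps)=I(\eps)+\sum\int\rho V_s\Big[X\Big(\frac{g^2}2-\frac{g^{\kappa_s}}{\kappa_s}\Big)-\frac{\eps^2}4g^{\kappa_s-2}\psi^2+\frac{s+2}{24}\eps^3\psi^3\Big]+O(\eps^4),
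\end{equation}
where $I(\eps):=\int\sigma g^2(Y^2+J\theta^2DX)$. As $\theta=\eps\psi+O(\eps^2)$, the coefficient of $\eps^2$ in \eqref{expand} is the right hand side of \eqref{second}.

Next, $Y=(\frac N2-X)\theta+\frac12D\theta$, $D(\sigma g^2)=(N-2X-2J)\sigma g^2$ and $D(J\theta^2)=(J^2-1)D\theta$. Two integrations by parts give
\begin{align*}
I(\eps)&=\int\sigma g^2\Big[\frac14(D\theta)^2+\Big(\frac N2-X\Big)J\theta^2+\Big(J+\frac12\Big)\theta^2DX\Big]\\
&=\int\sigma g^2\Big[\frac14(D\theta)^2-\frac12(J^2-1)D\theta+(J-1)^2+\Big(J+\frac12\Big)\theta^2DX\Big].
\end{align*}
Here $g(J-1)=\eps\psi$ and, up to $O(\eps^3)$,
\[
g\theta=\eps\psi-\eps^2\psi^2,\qquad gD\theta=\eps D\psi-\eps^2(2\psi D\psi-\psi^2),\qquad g(J^2-1)=2\eps\psi+\eps^2\psi^2.
\]
Hence the coefficient of $\eps^3$ in $I(\eps)$ is $-\int\sigma\psi(D\psi-\psi)^2-2\int\sigma\psi^3DX$, and the coefficient of $\eps^3$ in $e(\eps)$ is $-\cC(\chi)$.

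\medskip
\noindent\textbf{Step 2) Expansion in terms of $\varphi$.} We have $u_\eps=u$ outside a fixed ball, and $u_\eps=u+\eps\varphi+\eps^2\varphi_2+O(\eps^3)$ in $C^1$. Here $\varphi_2/u$ is a fixed polynomial in $\chi$, $D\chi$, $D^2\chi$, $X$ and $DX$. Since $u$ is a critical point of $E_\mu+\frac\omega2|\cdot|_2^2$ and the mass is constant,
\[
e(\eps)=e(0)+\eps^2\la L\varphi,\varphi\ra+\eps^3\Big(2\la L\varphi,\varphi_2\ra-\frac13\la f''(u)\varphi^2,\varphi\ra\Big)+O(\eps^4).
\]
Comparing with Step 1, and expanding the mass as well, we obtain \eqref{second} and
\[
\frac13\la f''(u)\varphi^2,\varphi\ra-2\la L\varphi,\varphi_2\ra=\cC(\chi),\qquad 2\la u,\varphi_2\ra=-\la\varphi,\varphi\ra.
\]
These three identities extend to every tempered $\chi$: apply them to $\chi\zeta(\cdot/n)$, with $\zeta$ a cut-off function, and use dominated convergence. If $L\varphi=-\tau u$, the last two give \eqref{third}.
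\end{proof}

\section{The index is at most one}\label{sec:index}

Let $(\omega,u)\in\Sigma$, and set
\[
m:=\int_0^r\rho,\qquad \eta:=\frac m\rho,\qquad \psi_0:=D\eta,\qquad \cN:=\cM\psi_0.
\]
We have $\rho\psi_0=\rho-(N-2X)m$, so that $D(\rho\psi_0)=2mDX>0$. Thus $\psi_0>0$ for $r>0$, and $\eta$ is strictly increasing. Substituting in the definition of $\cM$, and using \eqref{id1} and \eqref{id2}, we obtain
\begin{equation}\label{N}
\cN=\frac12\sigma DX-m(h-\omega)+\frac V4(Nm-\rho),\qquad D\cN=\frac{\rho X}4\Big(\sum(s-2)V_s-2\eta G\Big).
\end{equation}

\begin{lemma}\label{lem:picone}
We have $\cN>0$ for $r>0$. Moreover, let $\chi$ be tempered, and let $I\subset(0,+\infty)$ be an interval such that $\psi$ vanishes at its finite endpoints. Then
\[
\int_I\psi\,\cM\psi\ge\int_I\frac{\cN}{\psi_0}\psi^2.
\]
\end{lemma}

\begin{proof}
The bracket in \eqref{DPi} is decreasing, so $\Pi\ge2m(\sum(1-\gamma_s)h_s-\omega)$. Also $\gamma_sh_s=NV_s/(2s)$, and $Nm>\rho$ because $u$ is decreasing. Hence \eqref{N} gives
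\[
\cN\ge(Nm-\rho)\sum\Big(\frac14-\frac1{2s}\Big)V_s>0.
\]
For the inequality, we integrate over $I$ the Picone identity
\[
\psi\,\cM\psi=\frac{\cN}{\psi_0}\psi^2+\frac\sigma4\Big(D\psi-\psi\frac{D\psi_0}{\psi_0}\Big)^2-\frac14D\Big[\sigma\psi\Big(D\psi-\psi\frac{D\psi_0}{\psi_0}\Big)\Big].
\]
The boundary terms vanish, since $D\psi_0/\psi_0=2mDX/(\rho\psi_0)-N+2X$ is bounded near $0$ and has polynomial growth.
\end{proof}

\begin{proposition}\label{prop:index}
There exists $r_0>0$ such that $\la L\varphi_\chi,\varphi_\chi\ra>0$ for every tempered $\chi\not\equiv0$ with $\chi(r_0)=0$. Consequently the index of $u$ is at most one, and if $u$ is degenerate then $L\ge0$ on $T$.
\end{proposition}

\begin{proof}
If $r_1=0$ in \eqref{signG}, any $r_0$ works, by \eqref{second} and Lemma \ref{lem:picone}. Let then $r_1>0$, and define $c$ and $r_0\in(0,r_1)$ by
\[
c=\eta(r_0)=\frac{\int\rho XG_+\eta}{\int\rho XG_+}.
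\]
We first estimate $c$. Let $\Gamma(r):=\int_r^\infty XG_+$. Since $\kappa_q<2$,
\[
-DG=X\sum(s-2)(\kappa_s-2)V_s\ge(p-2)XG,
\]
and integrating over $(r,r_1)$ we get $G_+\ge(p-2)\Gamma$. Moreover $\int\rho XG_+\eta=\int\rho\Gamma$, and
\[
\int\rho XG_+=\int(N-2X)\rho\Gamma\ge N\int\rho\Gamma-\frac2{p-2}\int\rho XG_+.
\]
Thus $2c\le1/\gamma_p$. Recalling that $\gamma_p\le1$, we deduce that
\[
2cG_+\le\frac{\kappa_p-2}{\gamma_p}V_p\le(p-2)V_p.
\]

Now let $\cK(r):=\frac12\int_0^r\rho XG_+(c-\eta)$. By \eqref{N}, on $(0,r_1)$ we have
\[
D(\cN-\cK)=\frac{\rho X}4\Big(\sum(s-2)V_s-2cG\Big)>0.
\]
Both $\cN$ and $\cK$ vanish at $0$, and $\cK=0$ on $[r_1,+\infty)$ by the choice of $c$. Hence $\cK<\cN$ on $(0,+\infty)$.

If $\chi(r_0)=0$, the Cauchy--Schwarz inequality gives
\[
\chi(r)^2\le(c-\eta(r))\int_r^{r_0}\frac{\psi^2}{\psi_0},
\]
where the integral is oriented. If also $\chi\not\equiv0$, then by Fubini's theorem and Lemma \ref{lem:picone}
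\[
\frac12\int\rho XG_+\chi^2\le\int\frac{\cK}{\psi_0}\psi^2<\int\frac{\cN}{\psi_0}\psi^2\le\int\psi\,\cM\psi.
\]
By \eqref{second}, this proves the first assertion. The bound on the index follows by density.

Finally, let $\varphi\in T\setminus\{0\}$ satisfy $L\varphi\in\R u$. Then $\la L\varphi,\cdot\ra$ vanishes on $T$, and $\varphi=\varphi_{\chi_0}$ by Lemma \ref{lem:temp}. The first assertion forces $\chi_0(r_0)\ne0$. From any tempered $\chi$ we can therefore subtract a multiple of $\chi_0$ so that it vanishes at $r_0$, without changing $\la L\varphi_\chi,\varphi_\chi\ra$. By density, $L\ge0$ on $T$.
\end{proof}

\section{Degenerate solutions}\label{sec:deg}

In this section $(\omega,u)\in\Sigma$ is degenerate, and $\varphi=uz=\varphi_\chi\in T\setminus\{0\}$ solves $L\varphi=-\tau u$. The monotonicity of a quotient such as $z$ is also a key point in \cite{SZ}.

\begin{lemma}\label{lem:shape}
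After possibly changing the sign of $\varphi$, we have
\[
z'\le0,\qquad \chi>0,\qquad \tau>0,\qquad 0\le\psi\le N\chi,\qquad \int\rho XG\chi^3\ge0.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1) The signs of $z'$, $\chi$ and $\tau$.} For $t>0$ let $\Phi_t:=\mathbf 1_{(0,t)}-m(t)/m(\infty)$, so that $\int\rho\Phi_t=0$. If $y\in C^1([0,+\infty))$, $y'$ has polynomial growth and $\int\rho y=0$, then $y=-\int_0^\infty y'(t)\Phi_t\,dt$. Therefore
\[
\la L(uy),uy\ra=\int\sigma(Dy)^2-\int\rho Vy^2=\int\sigma(Dy)^2-\int_0^\infty\!\!\int_0^\infty k(t_1,t_2)y'(t_1)y'(t_2)\,dt_1dt_2,
\]
where $k(t_1,t_2):=\int\rho V\Phi_{t_1}\Phi_{t_2}$. This kernel is positive. Indeed, for $t_1\le t_2$ and $b:=V(t_1)(1-m(t_2)/m(\infty))$ we can write $k(t_1,t_2)=\int\rho\,\Phi_{t_1}(V\Phi_{t_2}-b)$, and both $\Phi_{t_1}$ and $V\Phi_{t_2}-b$ are positive for $r<t_1$ and negative for $r>t_1$.

If $z'$ changed sign, the choice $y'=-|z'|$ would give $\la L(uy),uy\ra<\la L\varphi,\varphi\ra=0$, against Proposition \ref{prop:index}. So we may assume that $z'\le0$. As $\int\rho z=0$ and $z\not\equiv0$, \eqref{inv} yields $\chi>0$. By Lemma \ref{lem:temp},
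\[
\tau\int\rho=\int\rho Vz=-\frac12\int\rho\chi DV>0.
\]

\noindent\textbf{Step 2) The signs of $\psi$ and of the integral.} Polarizing \eqref{second}, for every tempered $\xi$ we have
\[
-\int D\xi\;\cM\psi=\frac12\int\rho XG\chi\xi.
\]
Hence $D(\cM\psi)=\frac12\rho XG\chi$. Since $\cM\psi$ vanishes at $0$ and at infinity, \eqref{signG} implies that $\cM\psi\ge0$. If the set $\{\psi<0\}$ had a component $I$, then $\int_I\psi\,\cM\psi\le0$, against Lemma \ref{lem:picone}. Thus $\psi\ge0$, and the choice $\xi=\chi^2$ gives $\int\rho XG\chi^3=4\int\chi\psi\,\cM\psi\ge0$.

\medskip
\noindent\textbf{Step 3) The upper bound for $\psi$.} By \eqref{defchi}, $N\chi-\psi=2(z+X\chi)$. So we only have to consider a point $r$ where $z(r)<0$, and then $\varphi<0$ on $[r,+\infty)$. The function $v:=-u'>0$ solves $Lv=-(N-1)v/|x|^2$. Hence, for $t\ge r$,
\[
\big(t^{N-1}(v\varphi'-v'\varphi)\big)'=t^{N-1}v\Big(\tau u-\frac{N-1}{t^2}\varphi\Big)>0.
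\]
The Wronskian vanishes at infinity, so it is negative, and $|\varphi|/v$ increases on $[r,+\infty)$. By \eqref{inv},
\[
\frac{\rho\chi}2(r)=\int_r^\infty t^{N-1}u|\varphi|\,dt\ge r^{N-1}\frac{|\varphi(r)|}{v(r)}\int_r^\infty uv\,dt=\frac{\rho|z|}{2X}(r).
\]
This means that $z+X\chi\ge0$ at $r$.
\end{proof}

From now on $\varphi$ is normalized by $\tau=1$.

\begin{proposition}\label{prop:cubic}
We have $\cC(\chi)>0$.
\end{proposition}

\begin{proof}
Let $\ell:=\frac{N+1}2-X$, so that $D\sigma=(2\ell-3)\sigma$. Integrating by parts,
\[
\int\sigma\ell\psi^2(D\psi-\psi)=\frac13\int\sigma\psi^3(DX-2\ell^2).
\]
Expanding $\int\sigma\psi(D\psi-\psi+\frac13\ell\psi)^2\ge0$, we obtain the Hardy-type inequality
\[
\int\sigma\psi(D\psi-\psi)^2\ge\int\sigma\psi^3\Big(\frac13\ell^2-\frac29DX\Big).
\]
By Lemma \ref{lem:poh}, $\sigma DX\ge\beta\rho\sum V_s/s$ and $\sigma\ge\beta\rho V_q/(2qX)$. We also write $(\kappa_s-1)(\kappa_s-2)=(\kappa_s-2)^2+(\kappa_s-2)$, and discard the term $\frac16\int\rho XG\chi^3\ge0$. It follows that
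\[
\cC(\chi)\ge\int\rho(V_pF_p+V_qF_q),
\]
where, with $\delta:=2-\kappa_q\in(0,2)$,
\begin{align*}
F_p&:=\frac{(\kappa_p-2)^2}6X\chi^3+\frac{\kappa_p-2}4\chi\psi^2+\Big(\frac{16\beta}{9p}-\frac{p+2}{24}\Big)\psi^3,\\
F_q&:=\frac{\delta^2}6X\chi^3-\frac\delta4\chi\psi^2+B\psi^3,\qquad B:=\frac{16\beta}{9q}-\frac{q+2}{24}+\frac{\beta\ell^2}{6qX}.
\end{align*}
We show that $F_p>0$ and $F_q\ge0$ for $r>0$.

Since $\chi\ge\psi/N$ and $\kappa_p-2=N(p-\bar p)/2$, the sum of the last two terms of $F_p$ is at least
\[
\Big(\frac p{12}+\frac{16\beta}{9p}-\frac{3\bar p+2}{24}\Big)\psi^3\ge\Big(4\sqrt{\frac\beta{27}}-\frac{3\bar p+2}{24}\Big)\psi^3.
\]
The last bracket is at least $4/\sqrt{27}-7/12>0$ if $N\ge2$, and equals $4\sqrt{2/27}-5/6>0$ if $N=1$. Hence $F_p>0$.

Regarding $F_q$, recall that $q<4$ if $N\ge2$, and $q<6$ if $N=1$. Therefore
\[
B\ge b\Big(1+\frac{3\ell^2}{14X}\Big),\qquad\text{with $b=\frac7{36}$ if $N\ge2$, and $b=\frac7{27}$ if $N=1$}.
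\]
Consequently
\[
XB^2\ge b^2\Big(X+\frac37\ell^2\Big)=b^2\Big(\frac{N+1}2-\ell+\frac37\ell^2\Big)\ge b^2\Big(\frac{N+1}2-\frac7{12}\Big).
\]
Thus $36XB^2\ge539/432$ if $N\ge2$, and $36XB^2\ge245/243$ if $N=1$. In both cases $XB^2>1/36$, and the arithmetic-geometric mean inequality gives
\[
\frac{\delta^2}6X\chi^3+\frac B2\psi^3+\frac B2\psi^3\ge3\Big(\frac{\delta^2XB^2}{24}\Big)^{1/3}\chi\psi^2\ge\frac{(2\delta^2)^{1/3}}4\chi\psi^2\ge\frac\delta4\chi\psi^2.
\]
Hence $F_q\ge0$.
\end{proof}

We can now describe $\Sigma$ near a degenerate solution.

\begin{lemma}\label{lem:fold}
Let $(\omega_0,u)\in\Sigma$ be degenerate. Near this point $\Sigma$ is a $C^1$ curve $\omega\mapsto(\omega,u_\omega)$, with $\partial_\omega u_\omega=\varphi$ at $\omega_0$. The function $M(\omega):=\la u_\omega,u_\omega\ra$ satisfies $M'(\omega_0)=0$, and $M''(\omega_0)$ exists and is negative. For $\omega\ne\omega_0$ close to $\omega_0$ the solution $u_\omega$ is nondegenerate, with index $0$ if $\omega<\omega_0$ and index $1$ if $\omega>\omega_0$.
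\end{lemma}

\begin{proof}
If $w\in\Hr$ and $Lw=0$, then $\la u,w\ra=-\la L\varphi,w\ra=0$. So $w\in T$, and $w=0$ because Lemma \ref{lem:shape} excludes $\tau=0$. By the Fredholm alternative, $L$ is invertible on radial functions. It has exactly one negative direction in $\Hr$, since $L\ge0$ on $T$ and $\la Lu,u\ra=-\int\rho V<0$. The implicit function theorem gives the curve. The derivative $\varphi_\omega:=\partial_\omega u_\omega$ solves $L_\omega\varphi_\omega=-u_\omega$, where $L_\omega$ is the linearized operator at $u_\omega$. Hence $\varphi_{\omega_0}=\varphi$ and $M'(\omega_0)=0$. Using the equations for $\varphi$ and $\varphi_\omega$,
\begin{equation}\label{slope}
\frac12M'(\omega)=\la u_\omega,\varphi_\omega\ra=\la u_\omega-u,\varphi_\omega+\varphi\ra+\la(L_\omega-L)\varphi,\varphi_\omega\ra.
\end{equation}
Here $(L_\omega-L)\varphi=(\omega-\omega_0)\varphi-b_\omega(u_\omega-u)$, with
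\[
b_\omega:=uz\int_0^1f''(u+t(u_\omega-u))\,dt,\qquad |b_\omega|\le C|z|\sum\max\{u,u_\omega\}^{s-2}.
\]
By the uniform exponential decay, $b_\omega$ is uniformly bounded, and it tends pointwise to $f''(u)\varphi$. Dividing \eqref{slope} by $\omega-\omega_0$ and using \eqref{third}, we conclude that
\[
\frac12M''(\omega_0)=3\la\varphi,\varphi\ra-\la f''(u)\varphi^2,\varphi\ra=-3\,\cC(\chi)<0.
\]

Let now $\omega\ne\omega_0$ be close to $\omega_0$, and let $T_\omega$ be the space $T$ associated with $u_\omega$. The operator $L_\omega$ is still invertible, with one negative direction. The splitting $\Hr=T_\omega\oplus\R\varphi_\omega$ is orthogonal for its quadratic form, and $\la L_\omega\varphi_\omega,\varphi_\omega\ra=-\frac12M'(\omega)$ has the sign of $\omega-\omega_0$. The last assertion follows.
\end{proof}

\section{The global curve of positive solutions}\label{sec:global}

The equation $-\Delta v+v=\mu v^{q-1}$ has a unique positive solution $v_0\in\Hr$, and the linearized operator at $v_0$ is invertible on radial functions (see \cite{Kw}; for $N=1$ this is elementary). So, for small $\eps$, the equation
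\[
-\Delta v+v=\mu v_+^{q-1}+\eps v_+^{p-1}
\]
has a unique solution in a fixed neighborhood of $v_0$ in $\Hr$, depending continuously on $\eps$. Through the scaling
\begin{equation}\label{scal}
u(x)=\omega^{1/(q-2)}v(\sqrt\omega\,x),\qquad\eps=\omega^{(p-q)/(q-2)},
\end{equation}
these solutions define a connected arc $\Sigma_0\subset\Sigma$. In particular $\Sigma\ne\emptyset$. For $p<2^*$, the next lemma is close to the local uniqueness theorem in \cite{JZZ}.

\begin{lemma}\label{lem:small}
Every $(\omega,u)\in\Sigma$ of index $0$ has $E_\mu(u)<0$. If in addition $|u|_2$ is small enough, then $(\omega,u)\in\Sigma_0$.
\end{lemma}

\begin{proof}
Taking $\chi=1$ in \eqref{second}, we find $\int\rho XG\le0$. By \eqref{id1}, this reads
\[
(\kappa_p-2)\gamma_p|u|_p^p\le(2-\kappa_q)\gamma_q\,\mu|u|_q^q.
\]
Since $\kappa_q<\kappa_p$, we infer from \eqref{poh} that $2E_\mu(u)=\frac{\kappa_p-2}p|u|_p^p-\frac{2-\kappa_q}q\mu|u|_q^q<0$. We also see that $|\nabla u|_2^2$, $\omega|u|_2^2$ and $|u|_q^q$ are comparable, with constants independent of $u$. The Gagliardo--Nirenberg inequality $|u|_q^q\le C|\nabla u|_2^{\kappa_q}|u|_2^{q-\kappa_q}$ then gives $\omega^{1-\kappa_q/2}\le C|u|_2^{q-2}$.

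Let $(\omega_n,u_n)$ have index $0$, with $|u_n|_2\to0$, and define $v_n$ and $\eps_n$ by \eqref{scal}. Then $\eps_n\to0$, and $\|v_n\|^2$, $|v_n|_2^2$ and $|v_n|_q^q$ are comparable. By the Sobolev inequality, $\|v_n\|\ge c>0$, and for a small fixed radius $R$
\[
\int_{B_R}v_n^2\,dx\le|B_R|^{1-2/q}|v_n|_q^2\le\frac12|v_n|_2^2.
\]
By \eqref{univ}, $v_n\le Cr^{-2/(q-2)}$, which is square integrable outside $B_R$. Hence $\{v_n\}$ is bounded in $H^1$, and relatively compact in $L^2$ and in $L^q$. As $\eps_nv_n^{p-1}\to0$ in $H^{-1}$, the equation shows that it is relatively compact in $H^1$. Its only possible limit is $v_0$, and so $(\omega_n,u_n)\in\Sigma_0$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count} and of Theorem \ref{thm:curve}-($i$)]
At a nondegenerate solution, the differential of the map $(\omega,u)\mapsto(-\Delta u+\omega u-f(u),|u|_2^2)$ is injective, and hence invertible by the Fredholm alternative. Near such a point $\Sigma$ is a $C^1$ curve parametrized by the mass, along which the index is constant. Together with Lemma \ref{lem:fold}, this shows that $\Sigma$ is a one-dimensional $C^1$ manifold without boundary. The critical points of the mass on $\Sigma$ are the degenerate solutions, and all of them are strict local maxima.

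Let $\Sigma'$ be a connected component of $\Sigma$. By Lemma \ref{lem:comp}, the mass attains its maximum on $\Sigma'$. As it has no local minimum, $\Sigma'$ is not a circle, and there is no other critical point on $\Sigma'$. Thus the maximum point divides $\Sigma'$ into two arcs, and the mass decreases strictly along each of them. It tends to $0$ along both, for otherwise Lemma \ref{lem:comp} would make a closed half-line compact. By Lemma \ref{lem:fold}, the index is $0$ on one arc and $1$ on the other.

By Lemma \ref{lem:small}, the first arc meets $\Sigma_0$. So every component contains $\Sigma_0$, and $\Sigma$ is connected. Defining $a^*$ as the maximum of $|u|_2$ on $\Sigma$, we obtain the description of the curve, and the count for fixed $\mu$.

Finally, the substitution $u(x)=k\,v(k^{(p-2)/2}x)$ with $k^{p-q}=\mu$ reduces the equation to the case $\mu=1$, and $|u|_2^2=k^{2-\kappa_p}|v|_2^2$. Therefore $K^*:=\mu^{\kappa_p-2}(a^*)^{2(p-q)}$ does not depend on $\mu$.
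\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:curve}]
We mark with a tilde or a hat the quantities associated with $\tilde u=\tilde u_a$ or $\hat u=\hat u_a$. Let
\[
W_a:=r^{N-1}(\hat u\tilde u'-\hat u'\tilde u),\qquad d_a:=\hat h-\tilde h-(\hat\omega-\tilde\omega).
\]
Then $W_a'=r^{N-1}\hat u\tilde u\,d_a$, and $W_a$ vanishes at $0$ and at infinity. So $W_a>0$ for $r>0$ whenever
\begin{equation}\label{once}
\hat\omega>\tilde\omega,\quad d_a(0)>0,\quad\text{and $d_a$ has exactly one zero, which is simple}.
\end{equation}
We show that \eqref{once} holds for all $a\in(0,a^*)$. It is an open condition in $a$, by $C^1_{\rm loc}$ continuity and uniform decay.

It is also closed. At a limit point we have $W_a\ge0$, so that $\hat X\ge\tilde X$ and $\hat u/\tilde u$ is non-increasing. The two functions are distinct and have the same mass. Hence there is $\bar r>0$ such that $\hat u>\tilde u$ on $[0,\bar r)$ and $\hat u\le\tilde u$ on $[\bar r,+\infty)$. The function $t^s-\frac s2\tilde u(\bar r)^{s-2}t^2$ decreases for $0<t<\tilde u(\bar r)$ and increases afterwards. Evaluating it at $\hat u$ and at $\tilde u$ and integrating, we get $|\hat u|_s>|\tilde u|_s$ for $s=q,p$. Thus $\hat\omega>\tilde\omega$ by \eqref{poh}. Now $d_a<0$ on $[\bar r,+\infty)$, while $Dd_a=\tilde X\tilde V-\hat X\hat V<0$ on $(0,\bar r)$. Since $d_a$ must change sign, \eqref{once} follows.

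Finally, \eqref{once} holds for $a$ close to $a^*$. By Lemma \ref{lem:fold} and elliptic estimates, we have $\hat\omega>\tilde\omega$ and, in $C^1_{\rm loc}$,
\[
\frac{\hat u-\tilde u}{\hat\omega-\tilde\omega}\to u^*z,\qquad \frac{d_a}{\hat\omega-\tilde\omega}\to Vz-1\qquad\text{as }a\to a^*,
\]
where $V$ and $z$ refer to $u^*$. By Lemmas \ref{lem:temp} and \ref{lem:shape}, $\int\rho(Vz-1)=0$, and $(Vz)'<0$ at every $r>0$ where $z>0$. So $Vz-1$ is positive at $0$ and has exactly one zero, which is simple. Fix $R$ with $z(R)<0$ and $f'(u^*(R))<-\lambda^*$. For $a$ close to $a^*$ we have $\hat u(R)<\tilde u(R)$, and the maximum principle gives $\hat u\le\tilde u$, hence $d_a<0$, on $[R,+\infty)$. On $[0,R]$ we use the $C^1$ convergence.

Thus $\hat\lambda_a<\tilde\lambda_a$, and $\hat u_a/\tilde u_a$ is decreasing, for every $a<a^*$. Along either arc $dE_\mu/da=\lambda a$, so that
\[
E_\mu(\hat u_a)-E_\mu(\tilde u_a)=\int_a^{a^*}(\tilde\lambda_t-\hat\lambda_t)\,t\,dt>0.
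\]
The inequality $E_\mu(\tilde u_a)<0$ is in Lemma \ref{lem:small}.
\end{proof}

\section{Local minimizers and stability}\label{sec:stab}

For a solution $u$ of \eqref{stat}, let
\[
\mathcal A_\omega:=E_\mu+\frac\omega2|\cdot|_2^2,\qquad L_-:=-\Delta+\omega-\mu|u|^{q-2}-|u|^{p-2}.
\]
If $u$ is positive and radial, then $\mathcal A_\omega''(u)$ acts as $L$ on real parts and as $L_-$ on imaginary parts. Since $u>0$, we have $L_-\ge0$, with kernel spanned by $u$. Since $u'<0$, the decomposition in spherical harmonics shows that $L\ge0$ on the orthogonal complement of the radial functions, with kernel there spanned by the $\partial_ju$. We use two known facts.
\begin{itemize}
\item[(a)] Suppose that $\mathcal A_\omega''(u)$ is coercive in $H^1$ on the real $L^2$-orthogonal complement of $u,iu,\partial_1u,\dots,\partial_Nu$. Then $u$ is a local minimizer of $E_\mu|_{S_a}$ and, if $p<2^*$, it is orbitally stable \cite{We,GSS}.
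\item[(b)] If $p<2^*$ and the linearization of \eqref{nls} at a standing wave has an eigenvalue with positive real part, then the standing wave is not orbitally stable \cite{GO}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
The solution $\tilde u_a$ is nondegenerate and has index $0$. So $\mathcal A_\omega''(\tilde u_a)$ is positive definite on the space in (a). It is coercive there, being a compact perturbation of $-\Delta+\omega$. Hence $\tilde u_a$ is a local minimizer, and it is stable if $p<2^*$.

Conversely, let $u$ be any local minimizer of $E_\mu|_{S_a}$. The quadratic form of $\mathcal A_\omega''(u)$ is nonnegative on the functions orthogonal to $u$, and is bounded above by that of $L_-$. As $L_-u=0$, it follows that $L_-\ge0$ and that $u$ is a first eigenfunction of $L_-$. Thus $u$ is a constant multiple of a positive function, and by Theorem \ref{thm:curve} it lies in the orbit of $\tilde u_a$, of $\hat u_a$, or of $u^*$. The second case is impossible, since $\hat u_a$ has index $1$.

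To exclude $u^*$, take the curve of Lemma \ref{lem:fold}, with $\omega=\omega_0+\delta$. The function $v_\omega:=a^*u_\omega/|u_\omega|_2\in S_{a^*}$ equals $(1+O(\delta^2))u_\omega$. Since $u_\omega$ is a critical point of $\mathcal A_\omega$, for small $\delta>0$ we have
\begin{align*}
E_\mu(v_\omega)&=\mathcal A_\omega(u_\omega)-\frac\omega2(a^*)^2+O(\delta^4)\\
&=E_\mu(u^*)+\frac12\int_{\omega_0}^\omega\big(|u_t|_2^2-(a^*)^2\big)\,dt+O(\delta^4)\le E_\mu(u^*)-c\delta^3,
\end{align*}
with $c>0$. So $u^*$ is not a local minimizer, and ($i$) is proved.

It remains to prove that $\hat u_a$ is unstable. The operator $L_-^{1/2}$ maps $H^2$ onto the space of $H^1$ functions orthogonal to $\hat u_a$, on which $L$ has a negative direction. Hence the form of
\[
L_-^{1/2}LL_-^{1/2}=L_-^2-L_-^{1/2}VL_-^{1/2}
\]
takes a negative value. It is a relatively compact perturbation of the form of $L_-^2\ge0$, so the operator has an eigenvalue $-k^2$ with $k>0$. If $w$ is an eigenfunction, then $\varphi_1:=L_-^{1/2}w\ne0$ solves $L_-L\varphi_1=-k^2\varphi_1$. The linearization of \eqref{nls} is $\partial_t(\varphi_1,\varphi_2)=(L_-\varphi_2,-L\varphi_1)$, and $(\varphi_1,-L\varphi_1/k)$ is an eigenvector with eigenvalue $k$. We conclude by (b).
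\end{proof}

\end{document}
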